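\documentclass[a4paper,11pt,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist{itemsep=0em}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}
  {\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{$\Diamond$}}
  {\end{proof}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Opt}{\textup{\textsc{opt}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

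\title{\textbf{Time-Optimal Tree Exploration,\\ With and Without Randomness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In collective tree exploration, $k$ robots start at the root of an unknown tree, move simultaneously, and try to visit all vertices as early as possible. The competitive ratio of this problem has been open since 2004. The best published bounds are $\Oh(\log^2k)$ and, for deterministic algorithms, $\Omega(\log k/\log\log k)$. We prove that the ratio is $\Theta((\log k/\log\log k)^{3/2})$, for deterministic and randomized algorithms alike. Randomization thus gains at most a constant factor, in line with a conjecture of Cosson and Massouli\'e. The lower bound holds already on a critical Galton--Watson forest. The upper bound uses the principle behind the time-optimal $k$-server problem: when time is charged instead of distance, agents that are not working can be repositioned for free.
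\end{abstract}

\section{Introduction}

How well can depth-first search be parallelized? Fraigniaud et al.~\cite{FGKP} made this question precise in 2004 by introducing \emph{collective tree exploration}. A team of $k$ robots starts at the root of a tree with $n$ vertices and depth $D$. The edges at a vertex become known only when a robot gets there, and the team has to visit every vertex. There are two natural ways to charge for this.

\begin{description}
\item[The distance model.] An adversary decides which robot moves next, and every move costs $1$. This is known as \emph{asynchronous} exploration.
\item[The time model.] All robots may move at once, and such a step costs $1$ no matter how many of them do. This is the original, \emph{synchronous} problem and the subject of this paper.
\end{description}

Frei, Komm, Stocker, and Whittington~\cite{FKSW} study the same distinction for the $k$-server problem. Their key point is that charging only the longest move of a step lets all other servers move at no cost. Algorithms can then no longer be assumed to be lazy, and the competitive ratio changes. They use this freedom mainly on behalf of the offline solution, and obtain lower bounds that exceed those of the distance model.

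We use it on behalf of the online algorithm. The best known exploration algorithm for the time model comes from the distance model, where its ratio of $\Oh(\log^2k)$ is optimal. Any improvement must therefore exploit that the robots move simultaneously. We determine, up to a constant factor, how much can be gained in this way.

\subsection{Related Work}

We restrict ourselves to robots that communicate without restriction. Table~\ref{tab:results} gives an overview.

\paragraph*{The Distance Model.}
Cosson~\cite{Cos} reduced asynchronous exploration to a game on a growing tree, called tree-mining. Cosson and Massouli\'e~\cite{CM24} refined this approach to explore with $2n+\Oh(k^2D)$ moves, which gives a ratio of $\Oh(\sqrt k)$. They later proved a lower bound of $\Omega(\log^2k)$~\cite{CM25}, building on the work of Bubeck et al.~\cite{BCR} on randomized $k$-server and layered graph traversal. In 2026, they matched it with an $\Oh(\log^2k)$-competitive deterministic algorithm~\cite{CM26}.

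\paragraph*{The Time Model.}
Fraigniaud et al.~\cite{FGKP} gave an $\Oh(k/\log k)$-competitive algorithm. Better bounds followed for shallow trees~\cite{OS14} and for very large teams~\cite{DDKPU}. Every asynchronous guarantee carries over to the time model, and the best known upper bound is the $\Oh(\log^2k)$ obtained in this way~\cite{CM26}.

Dynia et al.~\cite{DLS} proved a lower bound of $\Omega(\log k/\log\log k)$ for deterministic algorithms in 2007. Disser et al.~\cite{DMNSS} extended it to a wider range of team sizes, but its order has not been improved. For randomized algorithms, Ortolf and Schindelhauer~\cite{OS12} showed $\Omega(\sqrt{\log k}/\log\log k)$ in the related setting of grids with obstacles. Cosson and Massouli\'e~\cite{CM25} conjectured informally that randomness is not a key resource for collective exploration.

\begin{table}
\centering\small
\caption{Bounds on the competitive ratio of collective tree exploration, with $\rho=\log k/\log\log k$. Upper bounds are in the first row and lower bounds in the second.}
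\label{tab:results}
\begin{tabular}{cccc}
\toprule
Distance model & Time model, before & \multicolumn{2}{c}{Time model, this paper}\\
\cmidrule(lr){1-1}\cmidrule(lr){2-2}\cmidrule(lr){3-4}
Deterministic & Deterministic & Deterministic & Randomized\\
\midrule
$\Oh(\log^2k)$ \cite{CM26} & $\Oh(\log^2k)$ \cite{CM26} & $\Oh(\rho^{3/2})$ [Cor.~\ref{cor:upper}] & $\Oh(\rho^{3/2})$ [Cor.~\ref{cor:upper}]\\
$\Omega(\log^2k)$ \cite{CM25} & $\Omega(\rho)$ \cite{DLS} & $\Omega(\rho^{3/2})$ [Th.~\ref{thm:lower}] & $\Omega(\rho^{3/2})$ [Th.~\ref{thm:lower}]\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Contribution}

We give \textbf{(1a)} for every positive integer $m$ a deterministic algorithm that takes time $\Oh(k^{42/m^2}n/k+m^3D)$ (Theorem~\ref{thm:upper}), and hence \textbf{(1b)} a competitive ratio of $\Oh((\log k/\log\log k)^{3/2})$ (Corollary~\ref{cor:upper}). We then prove \textbf{(2a)} a matching lower bound for randomized algorithms (Theorem~\ref{thm:lower}), which \textbf{(2b)} persists if an additive constant is allowed (Observation~\ref{obs:additive}). This settles the order of both the deterministic and the randomized competitive ratio, and separates the time model from the distance model. We have not optimized constants, and our algorithm is not computationally efficient.

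The following heuristic explains the exponent; the proofs do not rely on it. The active part of the tree branches on about $\log k$ distance scales. Suppose that the team advances at speed $v$. On each scale, the right division of the robots among the branches drifts like a random walk. Correcting the division whenever it is off by a relative amount $\varepsilon$ wastes a fraction $\varepsilon^2$ of the team through misallocation and a fraction $v/\varepsilon$ through travel. The best choice wastes $v^{2/3}$. These losses compound across the scales, so that a fraction $\exp(-\Theta(v^{2/3}\log k))$ does useful work. Keeping this fraction inverse polylogarithmic means $1/v\approx(\log k/\log\log k)^{3/2}$. Almost all robots are then unproductive at any given moment, and the algorithm never bounds the distance they travel.

Several ingredients have predecessors. Splitting depth-first searches whenever a spare robot arrives is the idea of tree-mining~\cite{Cos,CM24}. The link to layered trees is from~\cite{CM24}, and Bai et al.~\cite{BCC} used entropy to traverse unweighted layered trees. Passing to a known prior by the minimax theorem and then counting information is a method from bandit theory~\cite{BDKP,RV}. Resampling a decision as rarely as possible is used in~\cite{GVW}. Random-walk fluctuations on many scales also drive the lower bound of~\cite{BCR}.

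\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $z^+=\max\{z,0\}$. The subtree rooted at a vertex $r$ is $\Tr_r$. Entropy $H$ and relative entropy $\KL$ use natural logarithms.

\paragraph*{Collective Tree Exploration.}
An instance is a rooted tree with $n\ge2$ vertices and depth $D$. At time $0$, all $k\ge2$ robots are at the root. In each time step, every robot stays put or traverses one edge. When a vertex is first visited, the team learns the edges to its children. The cost is the first time by which all vertices have been visited. Requiring a return to the root would add at most $D$.

The optimal offline cost $\Opt$ is at least $\max\{D,(n-1)/k\}$. Cutting a depth-first tour into $k$ pieces shows $\Opt\le D+\lceil2(n-1)/k\rceil$. Hence $\Opt=\Theta(n/k+D)$. An algorithm is \emph{$c$-competitive} if its expected cost is at most $c\cdot\Opt$ on every tree. The tree does not depend on the algorithm's coin flips.

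\paragraph*{Standard Tools.}
We use the minimax theorem for finite zero-sum games, and the fact that a nonnegative martingale starting at $1$ ever exceeds $z$ with probability at most $1/z$. From information theory~\cite{CT}, we use the chain rule and the \emph{log-sum inequality}
\[\textstyle\sum_ia_i\ln(a_i/b_i)\ge\bigl(\sum_ia_i\bigr)\ln\bigl(\sum_ia_i/\sum_ib_i\bigr)\qquad(a_i,b_i\ge0).\]
We also use $\KL(q'\|q)\ge\sum_c(\sqrt{q'(c)}-\sqrt{q(c)})^2$, and Pinsker's inequality, by which two Bernoulli distributions with means $a$ and $b$ have relative entropy at least $2(a-b)^2$.

\paragraph*{Rounding in the Time Model.}
In the time model, shifting a whole line of agents by one edge takes a single step; compare~\cite[Thm.~2]{FKSW}. This lets us replace a random walker by a deterministic team at no cost.

\begin{lemma}\label{lem:round}
Let a random walker start at the root of a finite tree and move along at most one edge per round. Let $y_t(v)$ be the probability that it is at $v$ after round $t$. Then $k$ tokens starting at the root can be moved, each along at most one edge per round, such that at least $\lfloor ky_t(v)\rfloor$ of them are at $v$ after round $t$, for all $v$ and $t$. The moves up to round $t$ depend only on the distributions up to round $t$, and tokens only enter subtrees to which these distributions give positive probability.
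\end{lemma}

\begin{proof}
Let $Y(v)$ and $Y'(v)$ be $k$ times the probability that the walker is in $\Tr_v$ before and after a given round. We keep exactly $\lfloor Y(v)\rfloor$ tokens in $\Tr_v$. With $c$ ranging over the children of $v$, the number of tokens at $v$ is then $\lfloor Y(v)\rfloor-\sum_c\lfloor Y(c)\rfloor\ge\lfloor Y(v)-\sum_cY(c)\rfloor$, as required.

In the given round, we send a net number of $\lfloor Y'(v)\rfloor-\lfloor Y(v)\rfloor$ tokens down the edge above each $v$. The tokens at $v$ suffice for all moves that leave $v$ if and only if
\[\textstyle\sum_c\max\{\lfloor Y(c)\rfloor,\lfloor Y'(c)\rfloor\}\le\min\{\lfloor Y(v)\rfloor,\lfloor Y'(v)\rfloor\}.\]
The events that the walker is in $\Tr_c$ before or after the round are disjoint for distinct children $c$. Each of them implies that it is in $\Tr_v$ both before and after. So the inequality holds without the floors, and thus with them, because the floor function is superadditive.
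\end{proof}

\section{Results}

We prove the upper bounds in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}. The two sections are independent of each other.

\subsection{Upper Bounds}\label{sec:upper}

\paragraph*{A Tracking Game.}
We first solve a game for a single agent, who pays nothing for moving but has limited speed.

\begin{definition}\label{def:game}
Let $m$ and $N$ be positive integers and $R=8m^3$. The \emph{tracking game} has rounds $0,\dots,NR-1$, grouped into $N$ \emph{epochs} of $R$ rounds each. It is played on a growing tree whose layer $0$ is the root. At the start of epoch $e\in[N]$, layer $e$ is revealed. It has between $1$ and $k$ nodes, each with a parent in layer $e-1$.

The \emph{tracker} starts at the root. In round $t$ of epoch $e$, it first moves along at most one edge. Then a subset $S_t$ of layer $e$ is revealed, and the tracker scores a point if it is in $S_t$.

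The layers and the sets $S_t$ form a \emph{scenario}. A scenario is \emph{admissible} if it has a \emph{witness}: a path $x_0,\dots,x_N$ from the root to layer $N$ such that, in at least half of all rounds $t$, the set $S_t$ contains the path's node in the current layer.
\end{definition}

\begin{lemma}\label{lem:track}
There is a randomized tracker whose expected score on every admissible scenario is at least $NR\,k^{-42/m^2}/10$.
\end{lemma}

\begin{proof}
If we name the nodes of each layer by elements of $[k]$, the game is finite. By the minimax theorem, it suffices to attain the stated score against any known distribution on admissible scenarios. Fix such a distribution and a witness for each scenario.

Let $\G_t$ be everything that is revealed before the move of round $t$; for $t\ge NR$, let it be the whole scenario. For $t\ge(d-1)R$, define
\[q_d^t(c\mid v)=\Pr[x_d=c\mid x_{d-1}=v,\G_t]\qquad\text{and}\qquad\eta_d(t)=H(x_d\mid x_{d-1},\G_t).\]
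If the condition has probability zero, we use any distribution on the children of $v$. The function $\eta_d$ is nonincreasing. A revealed node determines its ancestors, so the chain rule gives
\begin{equation}\label{eq:chain}
\sum_{d=1}^e\eta_d(t)=H(x_e\mid\G_t)\le\ln k\qquad\text{for }t\ge(e-1)R.
\end{equation}

\step{Description of the tracker.}
The \emph{age} of layer $d$ in epoch $e$ is $e-d+1$. For $i\ge0$, \emph{stage} $i$ of layer $d$ consists of the $2^i$ epochs in which its age lies in $[2^i,2^{i+1})$. We cut this stage into $m^2$ \emph{periods} of $8m2^i$ rounds. The first round of a period is an \emph{update} of layer $d$.

Every node $v$ of layer $d-1$ that has children keeps a \emph{pointer} to one of them. At an update $s$ of layer $d$, before the move, this pointer is given the distribution $q_d^s(\cdot\mid v)$. If there was a previous update $s'$, we use a maximal coupling. That is, the pointer equals $c$ both before and after the update with probability $\min\{q_d^{s'}(c\mid v),q_d^s(c\mid v)\}$. Different nodes use independent coins.

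In each round, the tracker follows the pointers from the root as far as possible to find its \emph{target}, and takes a step toward it unless it is already there. We call a round \emph{regular} if it is not the first of its epoch.

\begin{claim}\label{clm:chase}
Let $t$ be a regular round of epoch $e$, and let $a_0,\dots,a_e$ be a path from the root to layer $e$. Suppose that, for every $d\in[e]$, the pointer of $a_{d-1}$ points to $a_d$ in the $2(e-d+1)$ rounds ending with round $t$. Then the tracker is at $a_e$ after round $t$.
\end{claim}

\begin{claimproof}
All these pointers exist in the stated rounds because $t$ is regular and $R\ge2$. We show for $h=e,\dots,0$ that after round $t-2h$, the tracker is within distance $2h$ of $a_e$. For $h=e$, every node is that close.

In the two rounds after round $t-2h$, the pointers of $a_0,\dots,a_{e-h}$ follow the path. The target thus lies in the subtree of $a_{e-h+1}$, and so in the ball of radius $2(h-1)$ around $a_e$. In a tree, a step toward a node of this ball approaches $a_e$ if it starts outside the ball, and stays in the ball otherwise. Two steps therefore suffice to reach the ball.
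\end{claimproof}

Write $q_d^t$ for the random variable $q_d^t(x_d\mid x_{d-1})$. The next claim bounds the damage done by an update.

\begin{claim}\label{clm:update}
Let $s'<s$ be updates of layer $d$, and let $J=\eta_d(s')-\eta_d(s)$. Then
\[\E\bigl[(\ln(q_d^s/q_d^{s'}))^+\bigr]\le J+2\sqrt{J\,\eta_d(s')}.\]
\end{claim}

\begin{claimproof}
Let $q=q_d^{s'}(\cdot\mid x_{d-1})$ and $q'=q_d^s(\cdot\mid x_{d-1})$. Given $\G_s$ and $x_{d-1}$, the node $x_d$ has distribution $q'$, and $\E[\KL(q'\|q)]=J$. Using $\ln z\le z-1$, we have
\[\sum_cq'(c)\Bigl(\ln\frac{q'(c)}{q(c)}\Bigr)^+=\KL(q'\|q)+\sum_cq'(c)\Bigl(\ln\frac{q(c)}{q'(c)}\Bigr)^+\le\KL(q'\|q)+\sum_c(q(c)-q'(c))^+.\]
Let $c^*$ be the first maximizer of $q$. The last sum is at most $\sum_{c\ne c^*}|q(c)-q'(c)|$. By the Cauchy--Schwarz inequality, its expectation is at most
\[\Bigl(\E\sum_c\bigl(\sqrt{q(c)}-\sqrt{q'(c)}\bigr)^2\Bigr)^{1/2}\Bigl(2\,\E\sum_{c\ne c^*}(q(c)+q'(c))\Bigr)^{1/2}\le\sqrt J\cdot\sqrt{4\Pr[x_d\ne c^*]}.\]
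Finally, $1-q(c^*)\le\ln(1/q(c^*))\le H(q)$, and so $\Pr[x_d\ne c^*]\le\eta_d(s')$.
\end{claimproof}

\step{Comparison with the posterior.}
Let $t$ be a regular round of epoch $e$, and let $a$ be a node of layer $e$. Let $y_t(a)$ be the probability, over the tracker's coins only, that it is at $a$ after round $t$. Let $\lambda_t(a)=\Pr[x_e=a\mid\G_{t+1}]$. We bound
\[\ell_t=\E\bigl[\ln(\lambda_t(x_e)/y_t(x_e))\bigr].\]

Fix $d\le e$, say in stage $i$, and let $s\le t$ be the last update of layer $d$. Claim~\ref{clm:chase} refers to fewer than $2^{i+2}$ rounds for this layer. They lie in the current period and possibly the previous one, which has at least $4m2^i$ rounds. Let $s'$ be the start of the previous period if they reach into it, and $s'=s$ otherwise. The pointers are independent, so $y_t(x_e)\ge\prod_d\min\{q_d^{s'},q_d^s\}$, where $s$ and $s'$ depend on $d$. Moreover, $\lambda_t(x_e)=\prod_dq_d^{t+1}$ and $\E[\ln q_d^t]=-\eta_d(t)$. Hence
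\begin{equation}\label{eq:loss}
\ell_t\le\sum_{d=1}^e\Bigl(\eta_d(s)-\eta_d(t+1)+\E\bigl[(\ln(q_d^s/q_d^{s'}))^+\bigr]\Bigr).
\end{equation}

We sum over the regular rounds. Let $\eta_{d,i}$ be the value of $\eta_d$ at the start of stage $i$, considering only stages that start during the game. Within a stage, the differences of $\eta_d$ in \eqref{eq:loss} telescope over the periods and add up to at most $8m2^i\eta_{d,i}$.

We assign the last term of \eqref{eq:loss}, if $s'\ne s$, to the stage $i$ that contains $s'$. There are at most $m^2$ such pairs $(s',s)$ per stage, and each occurs for at most $2^{i+3}$ rounds $t$. Their values $J$ sum to at most $\eta_{d,i}$, so their values $\sqrt J$ sum to at most $m\sqrt{\eta_{d,i}}$. By Claim~\ref{clm:update}, they contribute at most $2^{i+3}(1+2m)\eta_{d,i}\le24m2^i\eta_{d,i}$.

For $i\ge1$, the term $2^i\eta_{d,i}$ is at most twice the sum of $\eta_d((e-1)R)$ over the epochs $e$ of stage $i-1$. Also, $\eta_{d,0}\le\ln k$. With \eqref{eq:chain}, we obtain $\sum_{d,i}2^i\eta_{d,i}\le3N\ln k$, and therefore
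\[\sum_t\ell_t\le32m\sum_{d,i}2^i\eta_{d,i}\le96\,mN\ln k.\]
There are at least $7NR/8=7m^3N$ regular rounds. The average of $\ell_t$ over them is thus at most $14(\ln k)/m^2$.

\step{The score.}
Choose a regular round $t$ uniformly at random. Let $p=\E[\lambda_t(S_t)]$ and $\sigma=\E[y_t(S_t)]$. As $S_t$ is determined by $\G_{t+1}$, the value $p$ is the probability that $S_t$ contains a node of the witness. Hence $p\ge1/2-1/8>1/3$.

The average of $\ell_t$ is the relative entropy between two measures on triples $(t,\G_{t+1},a)$. One weights $a$ by $\lambda_t(a)$, and the other, whose total mass is at most $1$, by $y_t(a)$. Applying the log-sum inequality to the event $a\in S_t$ and to its complement gives
\[\frac{14\ln k}{m^2}\ge p\ln\frac p\sigma+(1-p)\ln(1-p)\ge\frac13\ln\frac1\sigma-\ln2.\]
Thus $\sigma\ge k^{-42/m^2}/8$, and the expected score is at least $7NR\sigma/8\ge NR\,k^{-42/m^2}/10$.
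\end{proof}

\paragraph*{From Tracking to Exploration.}
We now let the free robots imitate the tracker. It scores where a search is waiting for help.

\begin{theorem}\label{thm:upper}
For all integers $k\ge2$ and $m\ge1$, there is a deterministic algorithm that explores every tree in time $\Oh(k^{42/m^2}n/k+m^3D)$, where the hidden constant is absolute.
\end{theorem}

\begin{proof}
The algorithm makes \emph{attempts} with $N=1,2,4,\dots$. Each attempt starts afresh at the root and plays one tracking game with $N$ epochs.

\step{Jobs and ghosts.}
A \emph{job} consists of a visited vertex, called its \emph{anchor}, a nonempty set of edges from the anchor to its children, and a robot, called its \emph{worker}. The worker runs a depth-first search on these edges and everything below them. An edge is removed from the set once the worker has returned through it. When the set is empty, the job ends. Robots that are not workers are \emph{free}. Initially, there is one job, which has all edges at the root.

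Layer $e$ of the game has one node for each vertex that is an anchor at the start of epoch $e$. We call this vertex the \emph{image} of the node. The image of the game's root is the root of the tree, and it is the parent of the single node of layer $1$. For $e\ge2$, the parent of a node is the node of layer $e-1$ at which its jobs were anchored in the previous epoch. We will see that this is unambiguous.

We apply Lemma~\ref{lem:round} to the tracker of Lemma~\ref{lem:track}, and assign one token to each robot. The image of the token's position is the robot's \emph{ghost}.

\step{Description of an attempt.}
Round $t$ takes three time steps and proceeds as follows.
\begin{enumerate}
\item The tokens move. Then every free robot takes up to two steps toward its ghost.
\item As long as some job has at least two edges and a free robot stands at its anchor, the job hands over one edge that its worker has not entered. This edge forms a new job, with that robot as its worker.
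\item We let $S_t$ consist of the nodes of the current layer whose image is the anchor of a job with at least two edges.
\item Every worker takes one step of its search.
\end{enumerate}
At the end of each epoch, every job that has exactly one edge and whose worker is not at the anchor \emph{advances}. Its new anchor is the lower endpoint of that edge. Its new edges are those from the new anchor to its children through which the worker has not yet returned; if there are none, the job ends.

All jobs ever anchored at a vertex other than the root descend from the one job that advanced to it. Parents in the game are thus well defined. Adjacent nodes have equal or adjacent images, so a ghost moves along at most one edge per round.

Every unvisited vertex lies below an edge of some job. The attempt \emph{succeeds} as soon as no job is left. Suppose instead that a job is left after $N$ epochs, and that $N\ge2D$.

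\step{The scenario is admissible.}
Tracing the remaining job back through all handovers and advances gives a path $x_0,\dots,x_N$. If the traced job has just one edge in part~3 of some round, then it advances at the end of that epoch. This happens in at most $D$ epochs. In all rounds $t$ of any other epoch $e$, we have $x_e\in S_t$. So the path is a witness.

The scenario depends on the tracker's distributions $y_t$, but not on its coins. Lemma~\ref{lem:track} therefore applies and yields
\begin{equation}\label{eq:score}
\sum_ty_t(S_t)\ge NR\,k^{-42/m^2}/10.
\end{equation}

\step{The score is paid for by work.}
Let $W_t$ be the number of workers in part~3 of round $t$. The workers together traverse each edge at most once in each direction, so $\sum_tW_t\le2n$.

Let $F_t$ be the number of robots that are free, but away from their ghosts, after part~1. Consider the sum of the distances between the robots and their ghosts. In round $t$, each worker increases it by at most $2$. In part~1, each of the $F_t$ robots decreases it by at least $1$, and no free robot increases it. The sum starts at $0$, so $\sum_tF_t\le2\sum_tW_t$.

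In part~3, no free robot stands at the image of a node of $S_t$. Hence at most $W_t+F_t$ tokens are in $S_t$. By Lemma~\ref{lem:round}, at least $ky_t(S_t)-|S_t|\ge ky_t(S_t)-W_t$ tokens are there. Altogether,
\[k\sum_ty_t(S_t)\le\sum_t(2W_t+F_t)\le4\sum_tW_t\le8n.\]

Comparing this with \eqref{eq:score} shows that an attempt succeeds if $N\ge2D$ and $NR>80k^{42/m^2}n/k$. An attempt takes at most $6NR$ time steps, including the return to the root. Summing over the powers of two proves the theorem.
\end{proof}

\begin{corollary}\label{cor:upper}
There is a deterministic $\Oh((\log k/\log\log k)^{3/2})$-competitive algorithm. There is also a deterministic algorithm that takes time $\Oh(n/k+D\log^{3/2}k)$.
\end{corollary}

\begin{proof}
For large $k$, the choice $m=\lceil\sqrt{42\ln k/\ln\ln k}\,\rceil$ gives $k^{42/m^2}\le\ln k=\Oh(m^3)$. The second statement follows with $m=\lceil\sqrt{\ln k}\,\rceil$.
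\end{proof}

\subsection{Lower Bounds for Randomized Algorithms}\label{sec:lower}

As in the randomized lower bound of~\cite{FKSW}, we apply Yao's principle~\cite{Yao} to a distribution that keeps regenerating, and we must account for agents that reposition themselves for free. We do so by charging for where the robots are rather than for how far they move.

\begin{theorem}\label{thm:lower}
Every randomized algorithm for collective tree exploration has competitive ratio $\Omega((\log k/\log\log k)^{3/2})$.
\end{theorem}

\begin{proof}
The idea is as follows. To visit a new vertex, the team needs both a robot and a discovered but unvisited vertex in the same place at the same time. The number of such vertices in a subtree is a random walk that is driven by the exploration itself. The number of robots in the subtree can follow this walk only if robots pass through the subtree's root, where there is nothing left to do. An entropy argument adds up the resulting losses over all scales.

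\step{Description of the distribution of instances.}
The root has $k$ children. Every vertex of depth $1,\dots,k$ independently has $0$ or $2$ children, with probability $1/2$ each. The vertices of depth $k+1$ are leaves. Let $V$ be the set of vertices of depth $1,\dots,k$. The \emph{sign} $\xi_x\in\{-1,1\}$ of $x\in V$ is its number of children minus one.

We recall two facts about this branching process, started from one vertex and not truncated. First, the size $N_d$ of generation $d$ satisfies $\E[N_d]=1$ and $\E[N_d^2]=1+d$. Second, the probabilities $\pi_d=\Pr[N_d>0]$ satisfy $\pi_{d+1}=\pi_d-\pi_d^2/2$, and hence $\pi_d\le2/(d+2)$.

Each depth $1,\dots,k+1$ thus holds a number of vertices with mean $k$ and second moment at most $2k^2$. It follows that
\[\E[|V|]=k^2,\qquad\E[|V|^2]\le2k^4,\qquad\E[\Opt]\le3k+4\le5k.\]

We use the constants $p=e^{-114}$, $C=228/p^2$, and $\gamma=p/(76800\,C)$. For a small constant $\beta>0$ to be fixed at the end, let
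\[K=\Bigl\lfloor\beta\sqrt{\ln k/\ln\ln k}\Bigr\rfloor,\qquad T=\lfloor\gamma K^3k\rfloor,\qquad j=\lfloor\log_8(k/14)\rfloor,\qquad L_i=8^i.\]
We assume $k$ to be large; in particular, $K\ge3$ and $KL_j\le T$. Fix a deterministic algorithm that explores every tree of the distribution. We show that it needs more than $T$ steps with probability greater than $p^2/288$. Suppose that this is false.

\step{Work, robots, and frontier.}
Let $t_x$ be the time of the first visit to $x$. We let the robots rest before time $0$ and after the exploration. We define three measures on the pairs $(x,t)$, where $x$ is a vertex other than the root and $t$ is an integer. They are zero unless stated otherwise.
\begin{itemize}
\item The \emph{work} is $w(x,t)=1$ if $x\in V$ and $t=t_x$.
\item The \emph{presence} $\mu(x,t)$ is the number of robots at $x$ at time $t$.
\item The \emph{frontier} is $\zeta(x,t)=1$ if the parent of $x$ was visited before time $t$, and either $t\le t_x$ or $x\notin V$.
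\end{itemize}
Note that $w\le\mu$ and $w\le\zeta$. Let $Z_r(t)=\zeta(\Tr_r\times\{t\})$. It equals $1$ one step after the parent of $r$ is first visited. From then on,
\begin{equation}\label{eq:walk}
Z_r(t+1)-Z_r(t)=\sum_{x\in\Tr_r\cap V,\ t_x=t}\xi_x.
\end{equation}
The vertices first visited at time $t$ are determined by the signs seen earlier, and their own signs are fresh. So $Z_r$ is a nonnegative martingale. Likewise, the whole frontier has expected size $k$ at each time $t\ge1$.

Let $h_r(s)$ be the largest distance from $r$ to a vertex of $\Tr_r$ visited by time $s$, or $-\infty$ if there is none. It is nondecreasing in $s$. Where it is finite, it strictly increases from a vertex to its parent.

\step{Windows and probes.}
For the analysis only, we choose $\tau\in[KL_j]$ uniformly and independently of the tree. For $i\in[j]$, a \emph{window of level $i$} is an interval $I=\{s+1,\dots,s+P\}$ with $s\equiv\tau\pmod P$. We call $s$ its \emph{base}. There are two kinds of windows: \emph{long} ones with $P=KL_i$, and \emph{short} ones with $P=L_i$. In both kinds, the windows of level $0$ are single time steps. Each half of a window of level $i\ge1$ is a union of windows of the same kind and level $i-1$.

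Let $U$ be the union of the long windows of level $j$ that meet $[T]$, so that $|U|\le3T$. From now on, we only consider windows contained in $U$.

A \emph{probe of level $i\in[j]$} is a set $B=\Tr_r\times I$, where $r$ is not the root, $I$ is a window of level $i$ with base $s$, and
\[4L_i\le h_r(s)<8L_i.\]
The probe has the same kind as its window. As the values $h_r(s)$ are distinct along a path to the root, we have the following.
\begin{equation}\label{eq:overlap}
\text{Each pair $(x,t)$ lies in at most $4L_i$ probes of a given kind and level $i$.}
\end{equation}
Let $B_1$ and $B_2$ be the parts of $B$ in the first and second half of $I$. The probe is \emph{unsteady} if
\[|\zeta(B_2)-\zeta(B_1)|>2\zeta(B)/K.\]
The first claim says that a fast algorithm cannot do much work in unsteady probes.

\begin{claim}\label{clm:entropy}
For each of the two kinds,
\[\E\Bigl[\sum_{i=1}^j\ \sum_{B\text{ unsteady of level }i}\frac{w(B)}{L_i}\Bigr]\le700\,k^2K^2\ln K.\]
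\end{claim}

\begin{claimproof}
Fix the kind, the tree, and $\tau$. For $\nu\in\{\mu,\zeta\}$ and a set $A$ of pairs, let
\[f_\nu(A)=w(A)\ln(\nu(A)/w(A)),\]
with $f_\nu(A)=0$ if $w(A)=0$. This function is nonnegative because $w\le\nu$. It is superadditive on disjoint sets by the log-sum inequality. Let $A_0$ be the set of all pairs with time in $U$.

We decompose $A_0$ hierarchically. For each $i\in[j]$, choose an integer threshold $\theta_i\in(2L_i,16L_i]$ uniformly at random. The \emph{rank} of a pair $(r,t)$ is the largest $i\in[j]$ such that $h_r(s_i)\ge\theta_i$, where $s_i$ is the base of the level-$i$ window containing $t$. If there is no such $i$, the rank is $0$. If $(r,t)$ has rank $i$ and $I$ is the level-$i$ window containing $t$, we call $\Tr_r\times I$ a \emph{cell} of $r$.

The rank of $(r,t')$ is the same for all $t'\in I$, so the cells of $r$ partition $\Tr_r\times U$. Ranks do not increase from a vertex to its children. Hence a cell $\Tr_r\times I$ is partitioned into its \emph{stub} $\{r\}\times I$ and cells of the children of $r$. Its \emph{$\nu$-loss} is its value under $f_\nu$ minus the values of these parts. Losses are nonnegative. They telescope, so the $\nu$-losses of all cells sum to at most $f_\nu(A_0)$.

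Now let $B=\Tr_r\times I$ be an unsteady probe of level $i$ with base $s$ and $w(B)>0$. Write $L=L_i$, and let $\delta=\mu(\{r\}\times I)/\mu(B)$. Let $a$, $b_\mu$, and $b_\zeta$ be the fractions of $w(B)$, $\mu(B)$, and $\zeta(B)$ that lie in $B_1$. For $i'>i$, we have $h_r(s_{i'})\le h_r(s)<\theta_{i'}$. So $B$ is a cell whenever $\theta_i\le h_r(s)$. We bound its loss in two events.
\begin{itemize}
\item With probability at least $1/7$, we have $\theta_i\le h_r(s)$. The stub contains no work, since $r$ was visited by time $s$. By superadditivity, the $\mu$-loss of $B$ is at least $-w(B)\ln(1-\delta)\ge w(B)\delta$.
\item With probability $1/(14L)$, we have $\theta_i=h_r(s)$. Then the children of $r$ have rank below $i$ throughout $I$, so each of their cells in $B$ lies in $B_1$ or in $B_2$. The $\nu$-loss is thus at least $f_\nu(B)-f_\nu(B_1)-f_\nu(B_2)$. By Pinsker's inequality, this is at least $2w(B)(a-b_\nu)^2$. The two losses together are at least $w(B)(b_\mu-b_\zeta)^2$.
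\end{itemize}

Robots enter and leave $\Tr_r$ only through $r$. Their number in $\Tr_r$ therefore varies by at most $2\mu(\{r\}\times I)$ during $I$. This gives $|\mu(B_2)-\mu(B_1)|\le|I|\,\delta\mu(B)$, and so $|b_\mu-1/2|\le KL\delta/2$. As $B$ is unsteady, we have $|b_\zeta-1/2|>1/K$. It follows that $\delta\ge1/(K^2L)$ or $|b_\mu-b_\zeta|\ge1/(2K)$.

In both cases, the two losses of $B$ have a sum of at least $w(B)/(56K^2L)$ in expectation over the thresholds. The double sum in the claim is therefore at most $56K^2(f_\mu(A_0)+f_\zeta(A_0))$.

Finally, $\ln z\le z$ gives $f_\nu(A_0)\le3w(A_0)\ln K+\nu(A_0)/K^3$. We have $\E[w(A_0)]\le k^2$ and $\E[\nu(A_0)]\le3kT\le3k^2K^3$. Hence $\E[f_\mu(A_0)+f_\zeta(A_0)]\le12k^2\ln K$, and the claim follows.
\end{claimproof}

\step{Work makes probes unsteady.}
For a probe $B=\Tr_r\times I$ with $I=\{s+1,\dots,s+P\}$, define
\[g_I(t)=\frac2P\min\{t-s,\ s+P-t\},\qquad Q(B)=\sum_{x\in\Tr_r\cap V,\ t_x\in I}g_I(t_x)^2,\qquad z(B)=Z_r(s+1).\]
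Note that $Q(B)\le w(B)$. Both $z(B)$ and the property of being a probe are determined by $\tau$ and the history up to time $s$.

\begin{claim}\label{clm:martingale}
Conditioned on $\tau$ and the history up to time $s$, every probe $B$ with base $s$ satisfies
\[\E[Q(B)]\le10\,\E\bigl[w(B)\ind_{B\text{ unsteady}}\bigr]+\frac{32}{K^2}\bigl(z(B)^2+\E[w(B)]\bigr).\]
\end{claim}

\begin{claimproof}
Let $\Delta=2(\zeta(B_2)-\zeta(B_1))/P$ and $Q=Q(B)$. By \eqref{eq:walk}, we have $\Delta=\sum_xg_I(t_x)\xi_x$, summed over the same vertices as $Q$. Reveal their signs one at a time, in the order of the visits. Each coefficient is known before its sign, so $\E[\Delta^2]=\E[Q]$.

We also have $\E[\Delta^4/Q]\le10\,\E[Q]$, where $0/0=0$. To see this, let $\Delta_0$ and $Q_0$ be the partial sums before a sign with coefficient $g>0$ is revealed, and let $u=\Delta_0^2/(Q_0+g^2)$. The expected increase of the ratio is
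\[\frac{\Delta_0^4+6\Delta_0^2g^2+g^4}{Q_0+g^2}-\frac{\Delta_0^4}{Q_0}\le g^2(-u^2+6u+1)\le10g^2.\]

Let $\bar Z=\zeta(B)/P$ be the average of $Z_r$ over $I$. By \eqref{eq:walk} and convexity, $\E[\bar Z^2]\le z(B)^2+\E[w(B)]$. If $B$ is not unsteady, then $\Delta^2\le16\bar Z^2/K^2$. If it is, we use $\Delta^2\le\Delta^4/(20Q)+5Q$. Taking expectations gives
\[\E[Q]=\E[\Delta^2]\le\frac{16}{K^2}\E[\bar Z^2]+\frac12\E[Q]+5\,\E\bigl[Q\,\ind_{B\text{ unsteady}}\bigr].\]
The claim follows by rearranging and using $Q\le w(B)$.
\end{claimproof}

We call a long probe of level $i$ \emph{selected} if $z(B)\le CL_i$. We call a short probe $\Tr_r\times I$ of level $i$ with base $s$ \emph{selected} if $z(B)\le CL_i$ and $s-t_r\le8KL_i$. Again, this is determined by $\tau$ and the history up to the base. Summing over both kinds, let
\[X=\sum_{i=1}^j\ \sum_{B\text{ selected of level }i}\frac{Q(B)}{L_i}.\]
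We bound $\E[X]$ from above and from below.

\step{The upper estimate.}
Fix a level $i$ and write $L=L_i$. We sum the error terms of Claim~\ref{clm:martingale}, divided by $L$, over the selected probes of this level.
\begin{itemize}
\item By \eqref{eq:overlap}, the terms $w(B)/L$ of both kinds together have an expected sum of at most $8k^2$.
\item For long probes, we use $z(B)^2/L\le Cz(B)$. By \eqref{eq:overlap}, the values $z(B)$ for one window have an expected sum of at most $4Lk$. There are at most $3T/(KL)$ windows. The total is thus at most $12CkT/K\le12C\gamma K^2k^2$.
\item For short probes, we use $z(B)^2/L\le C^2L$. A vertex $r$ has at most $9K$ selected short probes, and none unless $\Tr_r$ has height at least $4L$. The expected number of such vertices is at most $k^2\pi_{4L}\le k^2/(2L)$. The total is thus at most $9C^2Kk^2/2$.
\end{itemize}
Combining this with Claims~\ref{clm:entropy} and~\ref{clm:martingale}, and using $384\,C\gamma=p/200$, we obtain for large $k$ that
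\begin{equation}\label{eq:above}
\begin{aligned}
\E[X]&\le14000\,k^2K^2\ln K+jk^2\Bigl(\frac{256}{K^2}+384\,C\gamma+\frac{144\,C^2}K\Bigr)\\
&\le14000\,k^2K^2\ln K+\frac{p\,jk^2}{100}.
\end{aligned}
\end{equation}

\step{The lower estimate.}
For $i\in[j-1]$, we call $x\in V$ \emph{$i$-typical} if it has an ancestor $u$ at distance $56L_i$, other than the root, such that $\Tr_u$ has height less than $57L_i$ and $Z_u(t)\le CL_i$ for all $t$.

\begin{claim}\label{clm:typical}
For each $i\in[j-1]$, the expected number of $i$-typical vertices $x$ with $t_x\le T$ is at least $pk^2/12$.
\end{claim}

\begin{claimproof}
Let $L=L_i$ and $d=56L\le7L_j\le k/2$. Condition on the existence of a vertex $u$ of depth between $1$ and $k/2$, and let $N_d$ count its descendants at distance $d$. They all belong to $V$.

Independently, each of them has a subtree of height less than $L$ with probability at least $1-\pi_L\ge e^{-2/L}$. Jensen's inequality, applied to the distribution of $N_d$ weighted by $N_d$, gives
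\[\E\bigl[N_d\ind_{\Tr_u\text{ has height}<57L}\bigr]\ge\E\bigl[N_de^{-2N_d/L}\bigr]\ge e^{-2(1+d)/L}\ge p.\]
The martingale $Z_u$ exceeds $CL$ with probability at most $1/(CL)$. By the Cauchy--Schwarz inequality,
\[\E\bigl[N_d\ind_{\max_tZ_u(t)>CL}\bigr]\le\sqrt{(1+d)/(CL)}\le p/2.\]
The expected number of such vertices $u$ is $k\lfloor k/2\rfloor\ge k^2/3$. So there are at least $pk^2/6$ many $i$-typical vertices in expectation.

By our assumption, the exploration is unfinished at time $T$ with probability at most $p^2/288$. The expected number of $x\in V$ with $t_x>T$ is thus at most $\sqrt{2k^4p^2/288}=pk^2/12$.
\end{claimproof}

Let $x$ be $i$-typical with $t_x\le T$, and let $y$ be its ancestor at distance $L_{i+1}$. Every ancestor $r$ of $x$ at a distance $d\le56L_i$ has a subtree of height less than $d+L_i$, and satisfies $Z_r\le CL_i$ at all times. We distinguish two cases.

\begin{itemize}
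\item \textit{Case 1: $t_x-t_y\ge KL_{i+1}$.} Let $I$ be the long window of level $i+1$ that contains $t_x$. Its base $s$ is at least $t_y$. Every ancestor $r$ of $x$ at a distance $d\in[5L_{i+1},7L_{i+1})$ thus satisfies $4L_{i+1}\le d-L_{i+1}\le h_r(s)<8L_{i+1}$. Hence $(x,t_x)$ lies in at least $2L_{i+1}$ selected long probes of level $i+1$.
\item \textit{Case 2: $t_x-t_y<KL_{i+1}$.} Let $I$ be the short window of level $i$ that contains $t_x$. Its base $s$ is at least $t_x-L_i$, and the ancestor of $x$ at distance $L_i$ has been visited by then. Every ancestor $r$ at a distance $d\in[5L_i,7L_i)$ thus satisfies $4L_i\le h_r(s)<8L_i$. It also lies below $y$, so $s-t_r<t_x-t_y<8KL_i$. Hence $(x,t_x)$ lies in at least $2L_i$ selected short probes of level $i$.
\end{itemize}

Neither typicality nor the case distinction depends on $\tau$. Over the choice of $\tau$, the position of $t_x$ in $I$ is uniform, so $g_I(t_x)\ge1/2$ with probability at least $1/2$. The pair $(x,i)$ therefore contributes at least $2\cdot\frac18=\frac14$ to $X$ in expectation over $\tau$. Different values of $i$ use probes of different kinds or levels. Claim~\ref{clm:typical} now gives
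\begin{equation}\label{eq:below}
\E[X]\ge(j-1)\,pk^2/48.
\end{equation}

\step{Applying Yao's principle.}
For $j\ge4$, the estimates \eqref{eq:above} and \eqref{eq:below} imply
\[pj/200\le14000\,K^2\ln K\le14000\,\beta^2\ln k.\]
Since $j\ge(\ln k)/3$ for large $k$, this is a contradiction once $\beta$ is a small enough absolute constant.

Every deterministic algorithm thus has expected cost at least $p^2T/288$ on our distribution. By averaging over the coin flips, so has every randomized algorithm. If such an algorithm is $c$-competitive, then $p^2T/288\le c\cdot\E[\Opt]\le5ck$. Hence $c=\Omega(K^3)=\Omega((\log k/\log\log k)^{3/2})$.
\end{proof}

The trees in this proof have bounded size for fixed $k$. This does not make the bound an artifact of small instances.

\begin{observation}\label{obs:additive}
Theorem~\ref{thm:lower} also holds for algorithms with expected cost at most $c\cdot\Opt+\alpha$, where $\alpha$ may depend on $k$.
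\end{observation}

\begin{proof}
Choose an integer $b\ge\max\{1,\alpha\}$. To explore a given tree, simulate such an algorithm on the tree in which every edge is replaced by a path with $2b+1$ edges. In step $t$, move each real robot to the original vertex that is nearest to its simulated counterpart at time $tb$. This is a move along at most one edge. It is also the only original vertex that the counterpart can visit in the next $b$ steps, so the simulation can continue. The expected cost is at most $(c(2b+1)\Opt+\alpha)/b\le(3c+1)\Opt$, and Theorem~\ref{thm:lower} applies.
\end{proof}

\section{Conclusion}

We have shown that collective tree exploration has competitive ratio $\Theta((\log k/\log\log k)^{3/2})$, and that randomization does not change this order. As for the $k$-server problem~\cite{FKSW}, charging time instead of distance leads to a different answer. Here it lowers the ratio, which is $\Theta(\log^2k)$ in the distance model. The hard instances do not have to be tailored to the algorithm: one critical branching process is as hard as the worst case, up to a constant factor.

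Some questions remain. Our algorithm needs unrestricted communication, and we do not know whether the same ratio can be reached with local communication. If the coefficient of $n/k$ is required to be constant, our bounds on the coefficient of $D$ still differ by a factor of $(\log\log k)^{3/2}$. Finally, our tracker is obtained from the minimax theorem, which amounts to solving a very large linear program. We expect that an explicit tracker can replace it.

\begin{conjecture}
The competitive ratio $\Oh((\log k/\log\log k)^{3/2})$ is attained by a deterministic algorithm whose total computation time is polynomial in $n$ and $k$.
\end{conjecture}

\end{document}
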